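\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cS{\mathcal S}

\begin{document}

\title{Markov Partitions with Exponential Tails for Equilibrium States of Hyperbolic Systems with Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two-dimensional hyperbolic maps whose singular curves are aligned as in dispersing billiards. Chen, Wang and Zhang constructed a first-return Markov partition with exponential tail for a mixing SRB measure, under a one-step expansion condition. We construct such a partition for every ergodic equilibrium state of every summable H\"older potential whose pressure exceeds its largest ergodic average. This inequality holds exactly when all equilibrium states have positive entropy. We assume no one-step expansion, complexity bound, time reversibility or upper bound on the derivative. For finite horizon Sinai billiards we obtain uniqueness and exponential mixing for all potentials $g-t\log J^uT$, with $g$ H\"older and $t\ge0$, that satisfy the inequality.
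\end{abstract}

\tableofcontents

\section{Introduction}

Dispersing billiards are the standard examples of uniformly hyperbolic maps with singularities. Their singular curves cut stable and unstable manifolds on every scale, so the finite Markov partitions of the Axiom A theory \cite{Bo75} are not available. Countable partitions for the smooth invariant measure go back to Bunimovich, Sinai and Chernov \cite{BS80,BSC90}. Young \cite{Y98} and Chernov \cite{C99} obtained exponential mixing from towers, which in general are only extensions of the system. Lima and Matheus \cite{LM18} gave finite-to-one codings of adapted hyperbolic measures, without an estimate of return times.

The main theorem of Chen, Wang and Zhang \cite[Theorem 1]{CWZ} provides a product set to which the \emph{first} return is Markov and has an exponential tail. It concerns one measure, a mixing SRB measure whose existence is assumed. It requires time reversibility and the one-step expansion condition of \cite{CZ09}. Under a further condition, \cite[Theorem 5]{CWZ} gives equilibrium states for $-t\log J^uT$ with $t$ near $1$, unique among the measures that lift to the tower.

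For finite horizon Sinai billiards more is known. Baladi and Demers \cite{BD22} proved uniqueness and exponential mixing for $0<t<t_*$, where $t_*>1$ is defined through a lower bound for the expansion. The measure of maximal entropy was constructed in \cite{BD20} under a sparse recurrence condition, and polynomial mixing rates were found in \cite{DK24}. Climenhaga and Day \cite{CD26} proved its existence and uniqueness for every table. Carrand \cite{Ca22} treated H\"older potentials under additional conditions. For piecewise hyperbolic maps with bounded derivative, Demers \cite{D21} proved exponential mixing of the measure of maximal entropy under a complexity assumption. Expansion and complexity assumptions can be hard to verify; see \cite{DST14}.

In this paper we extend the conclusion of \cite[Theorem 1]{CWZ} from the SRB measure to the equilibrium states of all \emph{hyperbolic} potentials. These are the potentials whose pressure $P$ is larger than their maximal ergodic average $\beta$. There are three further gains.
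\begin{itemize}
\item[(1)] The one-step expansion condition is replaced by the convergence of a series. This is no condition at all when the map has finitely many branches.
\item[(2)] Existence and finiteness of equilibrium states, SRB measures included, are proved, and all invariant measures compete in the variational problem.
\item[(3)] With finitely many branches, every ergodic measure of positive entropy has a first-return Markov partition.
\end{itemize}

The construction uses no growth lemma and no reference measure. We single out \emph{critical words}, which record that a cylinder runs along a singular curve or follows one of its own corners. One half of a critical word almost determines the other half. Hence these words have pressure at most $(P+\beta)/2$. At times that no long critical word overlaps substantially, pasts and futures can be exchanged freely, and the first return to such times is exactly Markov.

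Critical words are analogues of the kneading sequences behind Hofbauer's Markov diagram \cite{Ho79} and of the pruning front of \cite{CGP88}. The principle that a pressure gap for the obstructions to the Markov property gives exponential tails is found in \cite{Bu05,Cl18,BCS25}. The notion of a hyperbolic potential comes from one-dimensional dynamics \cite{IR12}.

Section \ref{s:res} contains the assumptions and the results. Critical words are introduced in Section \ref{s:strips}, and the product sets are built in Section \ref{s:prod}. Section \ref{s:main} proves the main theorem. Section \ref{s:other} treats general ergodic measures and SRB measures, and Section \ref{s:bil} treats billiards.

\section{Assumptions and Main Results}\label{s:res}

For $p,q\in\mathbb R^2$ write $p\le q$ if $p_1\le q_1$ and $p_2\le q_2$, and $p\ll q$ if both inequalities are strict. Write $p\preceq q$ if $p_1\le q_1$ and $p_2\ge q_2$. Any two points are comparable for at least one of $\le$ and $\preceq$. An arc is \emph{increasing} if it is totally ordered by $\le$, and \emph{decreasing} if it is totally ordered by $\preceq$. Its length is denoted by $|\cdot|$.

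\begin{definition}
An \emph{$s$-strip} is a nonempty, bounded, connected open set $V$ such that $p\le z\le q$ and $p,q\in V$ imply $z\in V$. A \emph{$u$-strip} is defined in the same way with $\preceq$.
\end{definition}

Thus an $s$-strip lies between two decreasing curves and a $u$-strip between two increasing curves.

\subsection{Assumptions}

Let $M\subset\mathbb R^2$ be bounded and open, and let $\{M_a\}_{a\in\cA}$ be a finite or countable family of disjoint open subsets of $M$. Let $T:\bigcup_aM_a\to M$ be injective and a $C^1$ diffeomorphism of each $M_a$ onto its image.

\medskip\noindent\textbf{(M1) Uniform hyperbolicity.} At each point the four entries of $DT$ are nonzero and have the same sign. There are $c>0$ and $\Lambda>1$ such that, wherever the derivatives exist,
\[
\|DT^nv\|\ge c\Lambda^n\|v\|\ \text{ for }v\ge0,\qquad
\|DT^{-n}v\|\ge c\Lambda^n\|v\|\ \text{ for }v\succeq0 .
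\]

\noindent\textbf{(M2) Singularities.} Each $M_a$ is an $s$-strip and each $TM_a$ is a $u$-strip.

\medskip
Assumption (M2) expresses the alignment and continuation of singular curves required in \cite[(H2)(2)]{CWZ}. Integrating $DT$ along segments shows that $T|_{M_a}$ sends distinct $\le$-comparable points to $\ll$-comparable points. It either always preserves their order or always reverses it. After a reflection of the plane, $T^{-1}$ also satisfies (M1) and (M2). So every statement below has a \emph{reversed} version, in which past and future, $u$ and $s$, and $\le$ and $\preceq$ are exchanged.

For a word $w=w_0\dots w_{n-1}$ over $\cA$ put
\[
V(w)=\{z:\ T^iz\in M_{w_i},\ 0\le i<n\},\qquad U(w)=T^nV(w).
\]
For the empty word both sets are $\mathbb R^2$. Distinct words of the same length have disjoint sets $V(w)$ and, by injectivity, disjoint sets $U(w)$. Call $w$ \emph{admissible} if $V(w)\neq\emptyset$. Then $uv$ is admissible if and only if $U(u)\cap V(v)\ne\emptyset$.

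Let $X\subset\cA^{\mathbb Z}$ consist of the sequences all of whose subwords are admissible, and let $\sigma$ be the shift. Let $\Omega\subset M$ be the set of points at which all $T^n$, $n\in\mathbb Z$, are defined. By Lemma \ref{l:strips} a point of $\Omega$ is determined by its itinerary, so we regard $\Omega$ as a subset of $X$. The other points of $X$ represent singular orbits.

\begin{definition}
A potential $\varphi:X\to\mathbb R$ is \emph{regular} if there are $C>0$ and $\theta,s\in(0,1)$ such that $|\varphi(x)-\varphi(y)|\le C\theta^j$ whenever $x_{[-j,j]}=y_{[-j,j]}$ and $j\ge0$, and
\begin{equation}\label{sum}
\sum_{a\in\cA}\ \sup_{x_0=a}e^{s\varphi(x)}<\infty .
\end{equation}
\end{definition}

If $\cA$ is finite, every function that is H\"older on each $M_a$ defines a regular potential. Write $S_n\varphi=\sum_{i<n}\varphi\circ\sigma^i$. For a word $w$ of length $n$ let $\omega(w)=\sup\{e^{S_n\varphi(x)}:x_{[0,n)}=w\}$, with $\sup\emptyset=0$. Then $\omega(uv)\le\omega(u)\omega(v)$. Put
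\[
Z_n=\sum_{|w|=n}\omega(w),\qquad P=\lim\frac1n\log Z_n,\qquad \beta=\lim\frac1n\sup S_n\varphi .
\]
An \emph{equilibrium state} is an invariant probability measure $\nu$ on $X$ with $\int\varphi\,d\nu>-\infty$ and $h_\nu+\int\varphi\,d\nu=P$. By Lemma \ref{l:var}, these are the maximizers of $h_\nu+\int\varphi\,d\nu$.

The last assumption is used only for SRB measures.

\medskip\noindent\textbf{(M3) Bounded distortion.} Lebesgue almost every point of $M$ lies in $\Omega$. There is a regular potential $\varphi_1$ such that $\|D_zT^nv\|\asymp e^{-S_n\varphi_1(x)}$, uniformly in $n$, $x\in X$, $z\in V(x_{[0,n)})$ and unit vectors $v\ge0$.

\subsection{Statement of Results}

A \emph{stable manifold} is a decreasing arc on which every $T^n$, $n\ge0$, is defined and has a decreasing image. \emph{Unstable manifolds} are defined by reversal. A \emph{hyperbolic product set} is a compact set $R^*\subset\Omega$ whose points carry stable and unstable manifolds such that $W^u(x)\cap W^s(y)$ is a single point of $R^*$ for all $x,y\in R^*$. A subset is an \emph{$s$-subset} if it contains $W^s(x)\cap R^*$ whenever it contains $x$, and similarly for \emph{$u$-subsets}. We write $R_n^*$ for the set of points of $R^*$ whose first return time to $R^*$ is $n$.

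\begin{theorem}\label{main}
Assume {\rm(M1)} and {\rm(M2)}, and let $\varphi$ be regular with $P>\beta$. Then $\varphi$ has at least one and at most finitely many ergodic equilibrium states. Each such state $\mu$ is carried by $\Omega$ and has entropy at least $P-\beta$. Moreover there is a hyperbolic product set $R^*$ with $\mu(R^*)>0$ and the following properties.
\begin{enumerate}
\item[(1)] \textbf{Decomposition:} the sets $R_n^*$ are disjoint compact $s$-subsets, and they cover $R^*$ modulo $\mu$.
\item[(2)] \textbf{Markov first return:} $T^nR_n^*$ is a $u$-subset of $R^*$.
\item[(3)] \textbf{Exponential tail:} $\sum_{k\ge n}\mu(R_k^*)\le C_*\theta_*^n$ for some $C_*>0$ and $\theta_*<1$.
\end{enumerate}
Hence $\{T^kR_n^*:0\le k<n\}$ is a Markov partition modulo $\mu$.

If instead $P=\beta>-\infty$, then $\varphi$ has an equilibrium state of zero entropy.
\end{theorem}

\begin{corollary}\label{c:mix}
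Each such $\mu$ is the average of $p\ge1$ measures that $T$ permutes cyclically. For each of them, $T^p$ has exponential decay of correlations and satisfies the central limit theorem for H\"older observables.
\end{corollary}

The Markov structure alone needs no potential.

\begin{theorem}\label{t:all}
Assume {\rm(M1)} and {\rm(M2)}, with $\cA$ finite. Every ergodic measure $\mu$ of positive entropy on $\Omega$ gives positive mass to a hyperbolic product set with properties {\rm(1)} and {\rm(2)}.
\end{theorem}

An invariant probability measure on $\Omega$ is an \emph{SRB measure} if it is an average of measures that are absolutely continuous on unstable manifolds.

\begin{theorem}\label{t:srb}
Assume {\rm(M1)--(M3)}. For $\varphi_1$ we have $P=0>\beta$, and its ergodic equilibrium states are exactly the ergodic SRB measures. Thus these exist, are finite in number, and satisfy {\rm(1)--(3)}.
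\end{theorem}

\begin{remark}
For $\varphi_1$, condition \eqref{sum} asks that the inverse expansions of the branches have a summable power $s<1$. The value of the sum plays no role, whereas one-step expansion requires a sum below $1$. On the other hand, \eqref{sum} runs over all branches and not only over those that meet a short curve. Also, (M1) and (M2) require coordinates adapted to the cones, as in billiards. For these two reasons Theorem \ref{t:srb} does not formally cover every abstract system allowed in \cite{CWZ}.
\end{remark}

Finally, let $T$ be the collision map of a planar Sinai billiard with disjoint $C^3$ scatterers of positive curvature and finite horizon. Let $M'$ be the set of points whose orbits have no tangential collision.

\begin{theorem}\label{t:bil}
Let $\varphi=g-t\log J^uT$, with $g$ H\"older and $t\ge0$. Suppose that
\begin{equation}\label{hyp}
\sup_\mu\Big(h_\mu+\int\varphi\,d\mu\Big)>\lim_{n\to\infty}\frac1n\sup_{M'}S_n\varphi ,
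\end{equation}
where $\mu$ ranges over all invariant probability measures on $M'$. Then exactly one measure attains the supremum. It satisfies {\rm(1)--(3)}, and Corollary \ref{c:mix} holds with $p=1$.
\end{theorem}

For $g=0$, let $P(t)$ be the left side of \eqref{hyp} and let $\chi=\lim\frac1n\inf\log J^uT^n$. The function $P(t)+t\chi$ is nonincreasing. So the theorem covers $0\le t<t_c$, where $t_c=\sup\{t:P(t)>-t\chi\}$. The endpoint in \cite{BD22} is $t_*=\sup\{t:P(t)>-t\log\Lambda_0\}$, where $\Lambda_0=1+2\tau_{\min}K_{\min}\le e^{\chi}$ is formed from the least free path and the least curvature. Hence $t_c\ge t_*>1$. No smallness of $g$ is required.

\section{Strips and Critical Words}\label{s:strips}

\subsection{Geometry of Strips}

\begin{lemma}\label{l:strips}
\begin{itemize}
\item[(a)] A $u$-strip $U$ contains the coordinatewise maximum $p\vee q$ and minimum $p\wedge q$ of any two of its points. If $p\le q$, they are joined by an increasing path in $U$.
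\item[(b)] The intersection of a $u$-strip and an $s$-strip is connected.
\item[(c)] For a nonempty admissible word $w$, the set $V(w)$ is an $s$-strip and $U(w)$ is a $u$-strip. If $p\le q$ lie in $V(w)$, then $|p-q|\le C\Lambda^{-|w|}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $p,q$ are not $\le$-comparable, then $p\vee q$ and $p\wedge q$ lie $\preceq$-between them. Now let $p\le q$ and let $\gamma$ be any path in $U$ from $p$ to $q$. The supremum of the compact set $\gamma[0,t]$ is the maximum of two of its points. So $t\mapsto q\wedge\sup\gamma[0,t]$ is an increasing path in $U$ from $p$ to $q$.

(b) If two points of the intersection are $\le$-comparable, the path from (a) stays in the $s$-strip. Otherwise use the reversed statement.

(c) Argue by induction on the length. The set $V(aw)=T^{-1}(TM_a\cap V(w))$ is connected by (b). It is $\le$-convex because $T$ is monotone on $M_a$. The claim for $U(w)$ is the reversed one. Finally, the segment from $p$ to $q$ lies in $V(w)$. Its image under $T^{|w|}$ is an increasing arc in $M$, of length at most $2\operatorname{diam}M$. Apply (M1).
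\end{proof}

By (c) and its reversal, for $x\in X$ the set
\[
Q_n(x)=U(x_{[-n,0)})\cap V(x_{[0,n]})
\]
has diameter at most $C\Lambda^{-n}$. The closures of these sets shrink to a point $\pi(x)$, and $\pi$ is continuous.

For an $s$-strip $V$ define
\[
V^+=\{z:\ z\ge p\text{ for some }p\in V\},\qquad V^-=\{z:\ z\le p\text{ for some }p\in V\}.
\]
These sets are open, and $V^+\cap V^-=V$. The \emph{sides} of $V$ are $\partial^\pm V=(\overline V\setminus V)\cap V^\pm$.

\begin{lemma}\label{l:sides}
If $z\in\partial^+V$, then every $z'\ll z$ close to $z$ lies in $V$. In particular, disjoint $s$-strips have disjoint sides $\partial^+$. The set $\partial^+V$ is a decreasing arc, so it meets every $u$-strip in a connected set. The analogous statements hold for $\partial^-V$.
\end{lemma}

\begin{proof}
Choose $p\in V$ with $p\ll z$. If $p\ll z'\ll z$, then $z'$ lies below the points of $V$ near $z$, so $z'\in V$. Therefore $\partial^+V$ consists of the upper endpoints of the segments in which lines of slope $1$ meet $V$. These lines form an interval, since $V$ is connected. No two points of $\partial^+V$ satisfy $z\ll z'$, for then $z\in V^+\cap V^-$. So $\partial^+V$ is a Lipschitz graph over that interval, totally ordered by $\preceq$.
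\end{proof}

\begin{definition}
The \emph{upper end} of a $u$-strip $U$ \emph{lies in} a set $E$ if $\{z\in U:z\ge p\}\subset E$ for some $p\in U$. The lower end is defined with $z\le p$, and the two ends of an $s$-strip are defined with $\preceq$. A strip \emph{crosses} $E$ if it meets $E$ and neither of its ends lies in $E$.
\end{definition}

By Lemma \ref{l:strips}(a), an end lies in at most one member of a disjoint family of sets.

\begin{lemma}\label{l:cross}
Suppose that the $s$-strip $V$ crosses the $u$-strip $U_0$. Then $U_0\subset V^+\cup V^-$.

Let also $V_0\supset V$ be an $s$-strip. Let $K\subset U_0$ be a connected set containing points $z_1\le p\le z_2$ with $p\in V_0$ and $z_1,z_2\notin V_0$. Then $K$ meets $V$. In particular, every $u$-strip in $U_0$ that crosses $V_0$ meets $V$.
\end{lemma}

\begin{proof}
Take $q\in V\cap U_0$ and $y_1,y_2\in V\setminus U_0$ with $y_1\preceq q\preceq y_2$. Suppose $z\in U_0$ is $\le$-comparable with no point of $V$. Since $V$ is connected, either all its points are $\preceq z$ or all are $\succeq z$. Then $y_2$ or $y_1$ lies $\preceq$-between $q$ and $z$, hence in $U_0$, a contradiction.

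For the second claim, $z_2\in V^-$ would give $z_2\in V_0$. So $z_2\in V^+$, and likewise $z_1\in V^-$. The connected set $K$ is covered by the open sets $V^\pm$ and meets both. It therefore meets their intersection $V$.
\end{proof}

\subsection{Edges and Ends}

Let $a$ be a letter and $v$ a nonempty word, with $av$ admissible. Put
\[
J^\pm(av)=\partial^\pm V(av)\setminus M_a\ \subset\ \partial^\pm M_a .
\]
This is the part of a side of $V(av)$ that is due to the first letter. It can only grow when $v$ is replaced by a prefix.

\begin{lemma}\label{l:edge}
Each of the sets $J^\pm(av)$ has at most two components.
\end{lemma}

\begin{proof}
Suppose $T|_{M_a}$ preserves $\le$; otherwise exchange the signs for $V(v)$. We claim that
\[
\partial^+V(av)\cap M_a=T^{-1}\big(\partial^+V(v)\cap TM_a\big).
\]
The inclusion $\subset$ follows from continuity and monotonicity. Conversely, let $z\in M_a$ and $Tz\in\partial^+V(v)$. Points $z'\ll z$ near $z$ satisfy $Tz'\ll Tz$, so they lie in $V(av)$ by Lemma \ref{l:sides}. Hence $z\in\partial^+V(av)$.

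The right side is connected by Lemma \ref{l:sides}. Thus $J^+(av)$ is an arc with one connected subset removed. The same holds for $J^-(av)$.
\end{proof}

We have $U(ua)=T(U(u)\cap M_a)$. Each end of $U(ua)$ \emph{corresponds} to the same end of $U(u)$ if $T|_{M_a}$ preserves $\le$, and to the opposite end otherwise. Say that an end of $U(ua)$ is \emph{born at $a$} if the corresponding end of $U(u)$ does not lie in $M_a$. If $u$ is empty, both ends are born at $a$.

\begin{lemma}\label{l:born}
Suppose an end of $U(ua)$ lies in $V(v)$. If it is not born at $a$, the corresponding end of $U(u)$ lies in $V(av)$. If it is born at $a$, then $U(u)$ meets $J^+(av)\cup J^-(av)$.
\end{lemma}

\begin{proof}
Consider the upper end and the order preserving case; the others are the same. Choose $p\in U(u)\cap M_a$ such that all points of $U(ua)$ above $Tp$ lie in $V(v)$. Then every $z\in U(u)\cap M_a$ with $z\ge p$ lies in $V(av)$.

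If all points of $U(u)$ above some $p'\in U(u)$ lie in $M_a$, then those above $p\vee p'$ lie in $V(av)$. Otherwise there is an increasing path in $U(u)$ from $p$ to a point outside $M_a$. Its first point outside $M_a$ belongs to $J^+(av)$.
\end{proof}

\subsection{Critical Words}

Fix finite sets $\cB_1\subset\cB_2\subset\dots$ with union $\cA$. They will be chosen in Section \ref{s:main}.

\begin{definition}\label{d:crit}
An admissible word $uav$ with $|u|=|v|=j\ge1$ has \emph{radius} $j$. It is \emph{forward critical} if one of the following holds.
\begin{itemize}
\item[(E)] $U(u)$ meets $J^+(av)\cup J^-(av)$.
\item[(T)] For some suffix $u'$ of $u$, possibly empty, an end of $U(u'a)$ that is born at $a$ lies in $V(v)$.
\end{itemize}
\emph{Backward critical} words are defined by reversal. The word is \emph{critical} if it is forward or backward critical, or if $a\notin\cB_j$.
\end{definition}

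\begin{proposition}\label{p:crit}
\begin{itemize}
\item[(a)] Every central subword of radius $j'\ge1$ of a critical word is critical.
\item[(b)] For each $j$, one can assign at most $2j+8$ words $v$ to each word $ua$, and at most $2j+8$ words $u$ to each word $av$, with the following property. If $uav$ is critical of radius $j$ and $a\in\cB_j$, then $v$ is assigned to $ua$ or $u$ is assigned to $av$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Conditions (E) and $a\notin\cB_j$ pass to central subwords. So does (T) when $|u'|\le j'$. When $|u'|>j'$, Lemma \ref{l:born} shows that the subword satisfies (E). The backward case is the reversed one.

(b) In case (T) there are $j+1$ suffixes with two ends each, which allows at most $2j+2$ words $v$.

For (E), fix $a$ and a sign, and work on the ordered arc $\Gamma=\partial^\pm M_a$. By Lemma \ref{l:sides}, the sets $U(u)\cap\Gamma$, $|u|=j$, are disjoint intervals. The sets $J^\pm(av)$, $|v|=j$, are also disjoint, and each consists of at most two intervals. When two intervals meet, one contains an initial segment of the other. Given $ua$, at most one $J^\pm(av)$ contains an initial segment of $U(u)\cap\Gamma$. Given $av$, at most two sets $U(u)$ contain an initial segment of a component of $J^\pm(av)$.

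Counting both signs, forward critical words require at most $2j+4$ words $v$ for each $ua$ and $4$ words $u$ for each $av$. Add the reversed count.
\end{proof}

\section{Renewal Times and Hyperbolic Product Sets}\label{s:prod}

\subsection{The Markov Property}

For $x\in X$ and $c\in\mathbb Z$, let $\rho_c(x)\in[1,\infty]$ be the least $j$ such that $x_{[c-j,c+j]}$ is not critical. By Proposition \ref{p:crit}(a), this word is critical exactly for $j<\rho_c(x)$. Also
\begin{equation}\label{stop}
\rho_c(x)\le j\ \text{ and }\ y_{[c-j,c+j]}=x_{[c-j,c+j]}\quad\Longrightarrow\quad\rho_c(y)=\rho_c(x).
\end{equation}

Fix $L\ge1$. Call $k$ a \emph{renewal time} of $x$ if
\[
\rho_c(x)\le L+|c-k|\qquad\text{for all }c\in\mathbb Z .
\]
Let $R$ be the set of $x\in X$ for which $0$ is a renewal time. It is closed, and it is compact because $x_c\in\cB_{L+|c|}$ on $R$. The \emph{state} of $x\in R$ is the word $x_{[-L,L]}$, so there are finitely many states. The conditions with $c\le0$ involve only $x_{(-\infty,L]}$, and those with $c\ge0$ involve only $x_{[-L,\infty)}$.

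\begin{lemma}\label{l:long}
Let $x\in R$. For $n<k\le0$, the strip $U(x_{[n,k)})$ crosses $V(x_{[k,L]})$. For $0\le k\le n$, the strip $V(x_{[k,n]})$ crosses $U(x_{[-L,k)})$.
\end{lemma}

\begin{proof}
The strips meet because $x\in X$. Suppose an end of $U(x_{[n,k)})$ lies in $V(x_{[k,L]})$. Follow it backwards with Lemma \ref{l:born}. We reach a time $c\in[n,k)$ such that an end of $U(x_{[n,c]})$, born at $x_c$, lies in $V(x_{(c,L]})$.

Put $j=L+|c|$, the length of $x_{(c,L]}$. If $c-n\le j$, then $x_{[c-j,c+j]}$ satisfies (T). Otherwise it satisfies (E), by Lemma \ref{l:born}. Both contradict $\rho_c(x)\le j$. The second claim is proved by reversal.
\end{proof}

\begin{lemma}\label{l:splice}
Let $x,y\in R$ have the same state. Then the sequence $[x,y]$ that agrees with $x$ on $(-\infty,L]$ and with $y$ on $[-L,\infty)$ belongs to $R$.
\end{lemma}

\begin{proof}
Put $U_0=U(x_{[-L,0)})$ and $V_0=V(x_{[0,L]})$, and let $n\ge L$. By Lemma \ref{l:long}, $U(x_{[-n,0)})\subset U_0$ crosses $V_0$, and $V(y_{[0,n]})\subset V_0$ crosses $U_0$. These two strips meet by Lemma \ref{l:cross}, so $[x,y]\in X$. It inherits the conditions with $c\le0$ from $x$ and those with $c\ge0$ from $y$.
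\end{proof}

\begin{lemma}\label{l:markov}
Let $0$ and $n>0$ be renewal times of $x$. Suppose that $y\in X$ agrees with $x$ on $[-L,n+L]$, that $\rho_c(y)\le L+|c|$ for $c\le0$, and that $\rho_c(y)\le L+c-n$ for $c\ge n$. Then $x$ and $y$ have the same renewal times in $[0,n]$.
\end{lemma}

\begin{proof}
For $0\le c\le n$ we have $\rho_c(x)\le L+\min(c,n-c)$. So $\rho_c(y)=\rho_c(x)$ by \eqref{stop}. For $k\in[0,n]$ and $c\notin[0,n]$, the inequality $\rho_c\le L+|c-k|$ holds for both sequences.
\end{proof}

The lemma applies whenever $y$ is obtained from $x$ by changing the past at time $0$, or the future at time $n$, as in Lemma \ref{l:splice}.

A \emph{return word of duration $n$} is a word $w=x_{[-L,n+L]}$, where $0$ and $n$ are renewal times of $x$. Let $R_w$ be the set of all such $x$. By Lemma \ref{l:markov}, $w$ determines the renewal times in between. If there are none, $w$ is \emph{primitive}.

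Let $G$ be the directed graph whose vertices are the states and whose edges are the primitive return words. By Lemmas \ref{l:splice} and \ref{l:markov}, every finite path in $G$ is realized by a return word. Since $R$ is closed, the bi-infinite paths in $G$ correspond bijectively to the points of $R$ with infinitely many renewal times in both directions. Under this bijection the first return map of $R$ is the shift.

\subsection{Stable and Unstable Manifolds}

For $x\in R$ write $U_0=U(x_{[-L,0)})$ and $V_0=V(x_{[0,L]})$, so that $Q_L(x)=U_0\cap V_0$. Put
\[
W^s(x)=U_0\cap\bigcap_nV(x_{[0,n]}),\qquad W^u(x)=V_0\cap\bigcap_nU(x_{[-n,0)}).
\]

\begin{lemma}\label{l:leaf}
If $x\in R$ and $\pi(x)\in Q_L(x)$, then $\pi(x)\in\Omega$ and its itinerary is $x$. Moreover $W^s(x)$ is a stable manifold through $\pi(x)$ with endpoints on $\partial U_0$, and $W^u(x)$ is an unstable manifold through $\pi(x)$ with endpoints on $\partial V_0$.
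\end{lemma}

\begin{proof}
Let $K=\bigcap_n\overline{V(x_{[0,n]})}$. We first show that $K\cap U_0=W^s(x)$. Let $z\in K\cap U_0$, and suppose inductively that $z\in V(x_{[0,k)})$. Then $T^kz\in U(x_{[-L,k)})$. By continuity, $T^kz$ lies in the closure of $V=V(x_{[k,2k+L]})$. Lemmas \ref{l:long} and \ref{l:cross} give $T^kz\in V^+\cup V^-$. If $T^kz\notin M_{x_k}$, then $x_{[-L,2k+L]}$ satisfies (E), contrary to $\rho_k(x)\le L+k$. This completes the induction.

The set $K$ is a nested intersection of continua, so it is connected. It contains no points $z\ll z'$. Indeed, the open segment between them would lie in every $V(x_{[0,n]})$, against Lemma \ref{l:strips}(c). Hence $K$ is totally ordered by $\preceq$.

Each $V(x_{[0,n]})$ crosses $U_0$. By compactness, $K$ contains points outside $U_0$ on both sides of $\pi(x)$. So $K$ is a decreasing arc, and $K\cap U_0$ is a subarc with endpoints on $\partial U_0$. Its image under $T^k$ lies in $\bigcap_nV(x_{[k,n]})$, so it is decreasing by Lemma \ref{l:strips}(c). The claims about the past follow by reversal.
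\end{proof}

\begin{proposition}\label{p:prod}
Let $x\in R$ and $\pi(x)\in Q_L(x)$. For all large $m$,
\[
R^*=\{y\in R:\ y_{[-m,m]}=x_{[-m,m]}\}
\]
is a hyperbolic product set. The sets $R_n^*$ are compact $s$-subsets, and the sets $T^nR_n^*$ are $u$-subsets.
\end{proposition}

\begin{proof}
Take $m\ge L$ so large that $\overline{Q_m(x)}\subset Q_L(x)$. By Lemma \ref{l:leaf}, $\pi$ identifies $R^*$ with a compact subset of $\Omega$. Lemma \ref{l:splice} gives $W^u(y)\cap W^s(y')=\{[y,y']\}\subset R^*$ for $y,y'\in R^*$.

By Lemma \ref{l:markov}, whether a point $y$ of the compact set $R^*\cap\sigma^{-n}R^*$ lies in $R_n^*$ depends only on $y_{[-m,n+m]}$. So $R_n^*$ is compact. The same lemma shows that $R_n^*$ is preserved by a change of the past at time $0$, and by a change of the future at time $n$, within $R^*$. These are the $s$-subset and $u$-subset properties.
\end{proof}

The next lemma supplies points to which the proposition applies.

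\begin{lemma}\label{l:mid}
Let $x^1,x^2,x^3\in R$ have the same state, pairwise different pasts and pairwise different futures. Then $\pi([x^i,x^k])\in U_0\cap V_0$ for some $i,k$.
\end{lemma}

\begin{proof}
For large $n$ the strips $V_k=V(x^k_{[0,n]})$ are disjoint, and so are the strips $U_i=U(x^i_{[-n,0)})$. Every $U_i$ meets every $V_k$.

The strip $U_1$ contains an increasing path that meets $V_0$ and has both endpoints outside $V_0$. By Lemma \ref{l:cross} it meets each $V_k$. Renumber the $V_k$ in the order in which the path meets them. For $k\ne l$ the set $V_k\cap U_0$ is connected, misses $V_l$, and is covered by $V_l^\pm$. Therefore
\begin{equation}\label{order}
V_k\cap U_0\subset V_l^-\setminus V_l^+,\qquad V_l\cap U_0\subset V_k^+\setminus V_k^-\qquad(k<l).
\end{equation}
Renumber the $U_i$ so that the reversed statement holds. In particular, each point of $U_1\cap V_0$ is $\preceq$ some point of $U_2$, and each point of $U_3\cap V_0$ is $\succeq$ some point of $U_2$.

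It suffices to show that every $z\in\overline{U_2\cap V_2}$ lies in $U_0\cap V_0$. Suppose $z\notin V_3^+\cup V_3^-$. Then $z$ is $\preceq$ all points of $V_3$ or $\succeq$ all of them, strictly in both coordinates. In the first case take $q\in V_3\cap U_1$. The points of $U_2$ near $z$ are $\preceq q$, and $q$ is $\preceq$ a point of $U_2$. So $q\in U_2$, which is false. The second case is excluded in the same way with $U_3$.

Thus $z\in V_3^+\cup V_3^-$. Since $V_3^+$ is open, \eqref{order} gives $z\in V_3^-$. Similarly $z\in V_1^+$. Hence $z\in V_0$, and by reversal $z\in U_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

The proof has four steps.
\begin{itemize}
\item[(i)] Equilibrium states exist on $X$.
\item[(ii)] Words largely covered by critical words have pressure below $P$, so every ergodic equilibrium state charges $R$.
\item[(iii)] Its induced measure on $R$ is a Gibbs measure for the graph $G$.
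\item[(iv)] A smaller product set inside $R$ has all the required properties.
\end{itemize}

\subsection{Existence of Equilibrium States}

Let $\nu$ be ergodic with $\int\varphi\,d\nu>-\infty$. The partition into letters has finite entropy, by \eqref{sum} and Jensen's inequality. Suppose $\cD_n$ is a set of words of length $n$ with $\nu\{x_{[0,n)}\in\cD_n\}\to1$. Then the theorems of Shannon--McMillan--Breiman and Birkhoff give
\begin{equation}\label{smb}
h_\nu+\int\varphi\,d\nu\le\liminf_{n\to\infty}\frac1n\log\sum_{w\in\cD_n}\omega(w).
\end{equation}

\begin{lemma}\label{l:var}
Every invariant measure with $\int\varphi\,d\nu>-\infty$ has $h_\nu+\int\varphi\,d\nu\le P$. If $P>-\infty$, there is an ergodic equilibrium state. If $P=\beta>-\infty$, there is an equilibrium state of zero entropy.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{smb} and ergodic decomposition.

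For the second we adapt Misiurewicz's proof of the variational principle. For a probability measure $\nu$ on $X$ put
\[
D_q(\nu)=\sum_{|w|=q}\nu[w]\log\frac{\nu[w]}{\omega(w)} .
\]
This function is convex, lower semicontinuous and at least $-\log Z_q$. Let $m_n$ give mass $\omega(w)/Z_n$ to one point of each cylinder $[w]$ of length $n$. Then $D_n(m_n)=-\log Z_n\le-nP$.

Entropy is subadditive and $\omega$ is submultiplicative. So when $[0,n)$ is cut into blocks, the sum of the values of $D$ on the blocks is at most $D_n$. Use blocks of length $q$ and average over the $q$ possible offsets. By convexity, the average $\nu_{n,q}$ of $\sigma^k_*m_n$ over $0\le k\le n-q$ satisfies
\[
D_q(\nu_{n,q})\le-qP+O_q(1/n).
\]
By \eqref{sum}, $(1-s)\sum_a\nu[a]\,|\log\omega(a)|\le D_1(\nu)+C$ for every $\nu$. Hence the sequence $\nu_{n,1}$ is tight. Any limit point $\nu$ is invariant, has $\int\varphi\,d\nu>-\infty$, and satisfies $D_q(\nu)\le-qP$ for all $q$. Now $\log\omega(x_{[0,q)})-S_q\varphi(x)$ is uniformly bounded. Dividing by $q$ gives $h_\nu+\int\varphi\,d\nu\ge P$. Almost every ergodic component of $\nu$ is then an equilibrium state.

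For the last claim choose $x^n$ with $S_n\varphi(x^n)\ge n\beta-1$. Their empirical measures are tight by \eqref{sum}. Any limit point has $\int\varphi\,d\nu\ge\beta=P$, so it is an equilibrium state of zero entropy.
\end{proof}

From now on $\Delta=P-\beta>0$. It is finite by Lemma \ref{l:var}. Since $\int\varphi\,d\nu\le\beta$, every equilibrium state has entropy at least $\Delta$.

\subsection{The Pressure Gap}

Choose the sets $\cB_j$ so that $Z_j^2\sum_{a\notin\cB_j}\omega(a)\le e^{j(P+\beta)}$. By Proposition \ref{p:crit}(b), the total weight $\omega$ of the critical words of radius $j$ is at most
\begin{equation}\label{half}
2(2j+8)\,Z_{j+1}\max_{|v|=j}\omega(v)+e^{j(P+\beta)}\ \le\ C_\varepsilon\,e^{(2j+1)(P+\varepsilon-\Delta/2)}
\end{equation}
for every $\varepsilon>0$.

Let $\cD_n$ be the set of words of length $n$ that contain disjoint critical subwords, each of radius at least $L$, with total length at least $n/3$. Put $\delta=\Delta/12$.

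\begin{lemma}\label{l:gap}
If $L$ is large, then $\sum_{w\in\cD_n}\omega(w)\le Ce^{n(P-\delta)}$.
\end{lemma}

\begin{proof}
Let $\varepsilon=\Delta/36$, and enlarge $C_\varepsilon\ge1$ so that also $Z_k\le C_\varepsilon e^{k(P+\varepsilon)}$ for all $k$. There are at most $n/(2L)$ subwords. For fixed positions of these subwords, \eqref{half} bounds the total weight by $C_\varepsilon^{1+n/L}e^{n(P+\varepsilon-\Delta/6)}$. The number of possible positions is at most $\big(\sum_{r\le n/(2L)}\binom nr\big)^2$. For large $L$, both this number and $C_\varepsilon^{n/L}$ are at most $e^{\varepsilon n}$. Finally $3\varepsilon-\Delta/6=-\delta$.
\end{proof}

Fix such an $L$. We use the fact that a finite family of intervals has a disjoint subfamily covering at least half of its union. To see this, take every second interval of a minimal subcover.

\begin{lemma}\label{l:charge}
\begin{itemize}
\item[(a)] The primitive return words of duration $n$ have total weight at most $Ce^{n(P-\delta)}$.
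\item[(b)] If $\nu$ is ergodic, $\int\varphi\,d\nu>-\infty$ and $\nu(R)=0$, then $h_\nu+\int\varphi\,d\nu\le P-\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
If $k$ is not a renewal time, then for some $c$ the word of radius $L+|c-k|$ centered at $c$ is critical. This word covers position $k$.

(a) Let $0$ and $n$ be consecutive renewal times and $0<k<n$. Then $L+|c-k|<\rho_c\le L+\min(|c|,|c-n|)$. So the critical word lies inside $[-L,n+L]$. Thus $(0,n)$ is covered by critical subwords of the return word. For large $n$ the return word therefore belongs to $\cD_{n+2L+1}$.

(b) Choose $K$ such that, with probability greater than $0.9$, position $0$ is covered by a critical word of radius between $L$ and $K$. By the ergodic theorem, with probability tending to $1$, such subwords of $x_{[0,n)}$ cover at least $0.8n$ positions. Then $x_{[0,n)}\in\cD_n$. Apply \eqref{smb} and Lemma \ref{l:gap}.
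\end{proof}

\subsection{The Gibbs Property}

We use the following known result \cite[Chapter 2]{MU03}, \cite{Sa03,BuS03}. The two-sided case reduces to the one-sided case by Sinai's coboundary argument, as in \cite[Section 3]{PSZ16}.

\begin{proposition}\label{p:gibbs}
Consider the shift on the bi-infinite paths of a strongly connected graph with finitely many vertices and at most countably many edges. Let $\psi$ vary by at most $C\theta^j$ on cylinders of radius $j\ge0$, and assume $\sum_e\sup_{[e]}e^{\psi}<\infty$, the sum being over edges. Let $P_\psi$ be the supremum of $h+\int\psi$ over invariant measures that use finitely many edges.

Then at most one invariant measure $\bar\nu$ has $\int\psi\,d\bar\nu>-\infty$ and $h_{\bar\nu}+\int\psi\,d\bar\nu\ge P_\psi$. If it exists, then equality holds, and $\bar\nu[e_1\dots e_k]\asymp\exp(S_k\psi-kP_\psi)$ uniformly over all paths.
\end{proposition}

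Let $\mu$ be an ergodic equilibrium state. By Lemma \ref{l:charge}(b), $\mu(R)>0$. The induced measure on $R$ is ergodic, so it lives on the paths of one strongly connected component $G'$ of $G$.

Let $\tau$ be the first return time to $R$, and put $\psi=S_\tau\varphi-\tau P$. Two paths that agree on $j$ edges in each direction give sequences that agree on $[-j,\tau+j]$. So $\psi$ has the required variation. It is summable by Lemma \ref{l:charge}(a).

By the formulas of Abramov and Kac, Lemma \ref{l:var} gives $P_\psi\le0$, while the induced measure has $h+\int\psi=0$. Proposition \ref{p:gibbs} now shows that $\mu$ is determined by $G'$. \emph{Hence there are finitely many ergodic equilibrium states.} It also gives
\begin{equation}\label{gibbs}
\mu(R_w)\asymp\omega(w)\,e^{-nP}
\end{equation}
for all return words $w$ in $G'$, where $n$ is the duration of $w$. As $\omega$ is multiplicative along paths up to a bounded factor, \eqref{gibbs} remains true conditionally on any past path that ends at the first state of $w$.

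\subsection{The Product Set and Its Tail}

Since $\mu$ has positive entropy, the distributions of the past and of the future have no atoms. So there are three paths in $G'$ that satisfy the hypothesis of Lemma \ref{l:mid}. That lemma gives a path $x$ in $G'$ with $\pi(x)\in Q_L(x)$. Let $R^*$ be the product set of Proposition \ref{p:prod}.

The set $R^*$ contains all paths that agree with $x$ on $m$ edges in each direction. Hence $\mu(R^*)>0$ by \eqref{gibbs}. Since $R^*\subset\Omega$, ergodicity gives $\mu(\Omega)=1$. Properties (1) and (2) follow from Proposition \ref{p:prod} and Poincar\'e recurrence.

For (3), start from the normalized measure $\mu|_R$. Let $\tau_1,\tau_2,\dots$ be the durations of the successive edges. By Lemma \ref{l:charge}(a) and the conditional form of \eqref{gibbs},
\[
\mathbb E\,e^{\delta(\tau_1+\dots+\tau_k)/2}\le C_1^k .
\]
From every vertex of $G'$, some path of bounded length ends with those $2m$ edges of $x$. By \eqref{gibbs}, such a path is followed with conditional probability bounded below. So the probability that none of the first $k$ returns to $R$ lies in $R^*$ is at most $C\theta_1^k$, for some $\theta_1<1$.

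Taking $k=\lfloor\eta n\rfloor$, we see that the probability of not visiting $R^*$ at any of the times $1,\dots,n$ is at most
\[
C\theta_1^{\eta n}+C_1^{\eta n}e^{-\delta n/2}.
\]
For small $\eta>0$ this decays exponentially, which proves (3).

The sets $T^kR_n^*$ are disjoint because $T$ is injective and the returns are first returns. They cover a set of full measure by ergodicity. The last assertion of the theorem is part of Lemma \ref{l:var}. \qed

\begin{proof}[Proof of Corollary \ref{c:mix}]
Induce on the set of points of $R$ with the same state as $x$. This set contains $R^*$, so its return time has an exponential tail. The induced system is a full shift on countably many symbols. By \eqref{gibbs} and Proposition \ref{p:gibbs}, it carries the Gibbs measure of a H\"older potential. By Lemma \ref{l:strips}(c), H\"older observables vary by exponentially small amounts on cylinders.

A tower with these properties and aperiodic return time has exponential decay of correlations and satisfies the central limit theorem \cite{Y98,Y99}, \cite[Theorem 4.7]{PSZ16}. Apply this to $T^p$, where $p$ is the greatest common divisor of the return times.
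\end{proof}

\section{Proofs of Theorems \ref{t:all} and \ref{t:srb}}\label{s:other}

\begin{proof}[Proof of Theorem \ref{t:all}]
Now $X$ is a subshift on a finite alphabet, so entropy is upper semicontinuous. By a theorem of Phelps \cite{Ph02}, every ergodic measure of such a system is the unique equilibrium state of some continuous potential. Let $\varphi$ be such a potential for $\mu$. If $P=\beta$, a measure maximizing $\int\varphi$ would be an equilibrium state of zero entropy. So $P>\beta$.

The proofs of \eqref{smb} and of Lemmas \ref{l:gap} and \ref{l:charge} do not use the H\"older property. Hence $\mu(R)>0$. Choose $x\in\Omega$ in the support of $\mu|_R$. Then $\pi(x)\in Q_L(x)$, and Proposition \ref{p:prod} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:srb}]
Let $W$ be an increasing arc and $w$ a word of length $n$. The arc $W\cap V(w)$ is mapped by $T^n$ to an increasing arc of bounded length. So (M3) gives
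\begin{equation}\label{len}
|W\cap V(w)|\le C\omega(w).
\end{equation}
Choose a segment $W$ of slope $1$ in which almost every point lies in $\Omega$. Summing \eqref{len} gives $Z_n\ge|W|/C$, so $P\ge0$. By (M1), $\beta\le-\log\Lambda$. Thus Theorem \ref{main} applies.

\emph{Equilibrium states are SRB, and $P=0$.} Let $\mu$ be an ergodic equilibrium state with product set $R^*$. The arcs $W^u(y)$, $y\in R^*$, have length bounded below, because $R^*$ is a compact subset of $V_0$.

Fix one of them, $W$. Let $y\in W\cap R^*\cap T^{-n}R^*$ have return word $w$ of duration $n$. Then $I_w=T^{-n}W^u(T^ny)$ is a subarc of $W$ that depends only on $w$ and contains $y$. By (M3), $|I_w|\asymp\omega(w)$. These arcs are disjoint for different $w$ of duration $n$, and $|I_w|\le C\Lambda^{-n}$. Every return word of duration $n$ realized in $R^*\cap T^{-n}R^*$ occurs on $W$, by Lemma \ref{l:splice}. So \eqref{gibbs} gives
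\[
\mu(R^*\cap T^{-n}R^*)\le Ce^{-nP}|W| .
\]
The Ces\`aro averages of the left side converge to $\mu(R^*)^2>0$. Hence $P=0$.

Disintegrate $\mu|_R$ according to the past, and let $\mu_W$ be the restriction to $R^*$ of the conditional measure that belongs to $W$. For almost every $W$, \eqref{gibbs} gives $\mu_W(R_w)\le C|I_w|$. Let $E\subset W$ be compact and of zero length. Then $\mu_W(E\cap T^{-n}R^*)$ is at most a constant times the length of the $C\Lambda^{-n}$-neighborhood of $E$ in $W$. So it tends to $0$. By the ergodic theorem its Ces\`aro limit is $\mu_W(E)\mu(R^*)$, for almost every $W$ and all $E$. Hence $\mu_W$ is absolutely continuous. Since $\mu$ is the sum of the measures $T^k_*(\mu|_{R_n^*})$, $0\le k<n$, it is SRB.

\emph{Ergodic SRB measures are equilibrium states.} Let $\mu$ be one. Suppose $\cD_n$ are sets of words of length $n$ with $\sum_n\sum_{w\in\cD_n}\omega(w)<\infty$. By \eqref{len} and the Borel--Cantelli lemma on unstable manifolds, $\mu$-almost every $x$ has $x_{[0,n)}\notin\cD_n$ for all large $n$.

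First take $\cD_n=\{w:\omega(w)\le e^{-Kn}\}$. Its weight is at most $e^{-(1-s)Kn}\big(\sum_a\omega(a)^s\big)^n$, which is summable for large $K$. Hence $\int\varphi_1\,d\mu\ge-K$. Next take $\cD_n=\{w:\omega(w)\le e^{-\varepsilon n}\mu[w]\}$. The Shannon--McMillan--Breiman theorem gives $h_\mu+\int\varphi_1\,d\mu\ge-\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

\section{Application to the Lorentz Gas}\label{s:bil}

\subsection{Verification of the Assumptions}

The collision space is a finite union of cylinders with coordinates $z=(r,\vartheta)$, $|\vartheta|\le\pi/2$. Write $Tz=(r_1,\vartheta_1)$. Let $\tau$ now denote the free path, and let $K,K_1$ be the curvatures at the two collisions. We use the following facts from \cite{CM}.

\begin{itemize}
\item[(B1)] (Sections 2.11 and 4.4.) The map expands unstable cones uniformly, and
\[
DT=\frac{-1}{\cos\vartheta_1}N,\qquad
N=\begin{pmatrix}\tau K+\cos\vartheta&\tau\\ \tau KK_1+K\cos\vartheta_1+K_1\cos\vartheta&\tau K_1+\cos\vartheta_1\end{pmatrix}.
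\]
\item[(B2)] (Chapter 4.) Off the boundary, the singular set $\cS_1$ of $T$ is a finite union of strictly decreasing curves, and its complement has finitely many components. Each of these curves continues monotonically within $\cS_1$ up to the boundary. The reversed statements hold for $T^{-1}$.
\item[(B3)] (Sections 7.11--7.13; see also \cite[Section 5]{BD20}.) There is a rectangle, bounded by stable and unstable manifolds, with the following property. For every unstable curve $W$, every stable curve $W'$ and all large $n$, a smooth piece of $T^nW$ runs across it between its stable sides, and a smooth piece of $T^{-n}W'$ runs across it between its unstable sides.
\end{itemize}

The entries of $N$ lie between two positive constants. So $DT$ maps the closed positive quadrant into the unstable cone, with stretch bounded below. Together with time reversal, this gives (M1).

Cut each cylinder along one vertical line to obtain open rectangles $B$. If $t>0$, fix $q>\max(1,2/t)$ and cut these further along the lines $\cos\vartheta=k^{-q}$, $k\ge2$. If $t=0$, make no further cuts. Call the resulting rectangles $H$. The sets $M_a$ are the components of the sets $(B\setminus\cS_1)\cap T^{-1}H$.

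Each component $D$ of $B\setminus\cS_1$ is an $s$-strip. Indeed, if $p\le z\le p'$ with $p,p'\in D$ and $z\in\cS_1$, the continued curve through $z$ would separate $p$ from $p'$. The lift of $T|_D$ to the universal cover of the target cylinder is monotone, and $M_a$ is a component of the preimage of one lift of $H$. So $M_a$ is an $s$-strip. The same argument for $T^{-1}$ shows that $TM_a$ and the lift of $TD$ are $u$-strips. This proves (M2). By Lemma \ref{l:strips}(b), each $H$ gives rise to a bounded number of letters.

We check that $\varphi$ is regular. This is clear for $t=0$, so let $t>0$. On each $M_a$ the entries of $N$ are Lipschitz functions of the pair $(z,Tz)$. The function $\log\cos\vartheta_1$ is uniformly H\"older in $Tz$, with exponent $1/(q+1)$. The matrices $N$ contract the directions in the positive quadrant uniformly in Hilbert's metric. By Lemma \ref{l:strips}(c), the unstable direction and $\log J^uT$ are therefore determined up to $O(\theta^j)$ by the letters in positions $-j,\dots,j$. Finally $J^uT\asymp1/\cos\vartheta_1$, so \eqref{sum} with $s=1/2$ reduces to $\sum_kk^{-qt/2}<\infty$.

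Images of the cutting lines are strictly increasing curves. So only countably many points of these lines return to them, and an ergodic measure that charges them is periodic. Its free energy $h+\int\varphi$ is then at most the right side of \eqref{hyp}, which is itself at least $\beta$. All other ergodic measures on $M'$ are carried by $\Omega$. Hence \eqref{hyp} implies $P>\beta$. By Theorem \ref{main}, the supremum in \eqref{hyp} equals $P$, and it is attained exactly at the equilibrium states of $\varphi$.

\subsection{Proof of Theorem \ref{t:bil}}

It remains to prove uniqueness and aperiodicity.

Call a one-sided sequence $v$ \emph{exceptional} if some end of some $U(u)$ lies in $V(v')$ for every prefix $v'$ of $v$. Define exceptional pasts by reversal. There are only countably many of each.

Let $\xi\in\Omega$, and suppose that no tail of its future or of its past is exceptional. We claim that $\rho_c(\xi)<\infty$ for every $c$. The letter $\xi_c$ lies in $\cB_j$ for large $j$. Condition (E) fails at some radius $j_0$, since the sets $Q_j(\sigma^c\xi)$ shrink to a point of $M_{\xi_c}$. By Lemma \ref{l:born}, condition (T) at a radius $j\ge j_0$ can then only involve one of finitely many ends, those with $|u'|<j_0$. If (T) held for all large $j$, the future $\xi_{(c,\infty)}$ would be exceptional. The backward conditions are handled by reversal, and the claim follows.

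Let $\mu_1,\mu_2$ be ergodic equilibrium states, possibly equal, with product sets $R^{*,1},R^{*,2}$. Their pasts and futures have no atoms. So we can choose $x\in R^{*,1}$ that returns to $R^{*,1}$ infinitely often in the past and has no exceptional past tail. Only countably many points of $W^u(x)$ ever hit a cutting line. Choose $y\in R^{*,2}$ that returns to $R^{*,2}$ infinitely often in the future, has no exceptional future tail, and is such that $W^s(y)$ contains no forward image of those points. Excluding countably many further pasts and futures, we may also assume that no tail of the past of $x$ or of the future of $y$ is a tail of an exceptional sequence.

By (B3), for every large $n$ there is $\xi\in W^u(x)$ with $T^n\xi\in W^s(y)$, and $\xi\in\Omega$ by the choice of $y$. The itinerary $\xi$ agrees with $x$ on $(-\infty,L]$, and $\sigma^n\xi$ agrees with $y$ on $[-L,\infty)$. By \eqref{stop}, $\rho_c(\xi)=\rho_c(x)$ for $c\le0$ and $\rho_c(\xi)=\rho_{c-n}(y)$ for $c\ge n$. The finitely many remaining values are finite, by the claim.

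Take large $k,l$ with $\sigma^{-k}x\in R^{*,1}$ and $\sigma^ly\in R^{*,2}$. Then $-k$ and $n+l$ are renewal times of $\xi$. So $G$ contains a path of duration $k+n+l$ from the state of $R^{*,1}$ to the state of $R^{*,2}$.

By symmetry these two states lie in the same strongly connected component, so $\mu_1=\mu_2$. Now use $n$ and $n+1$ with the same $k$ and $l$. This gives closed paths of consecutive durations, so $p=1$. \qed

\end{document}
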